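\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\vd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Non-explosion for systems of SPDEs\\ beyond the Young regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the renormalised solution of the system
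$$
\partial_tY=\Delta Y+\sum_i\si_i(Y)\zeta_i,\qquad Y(t,x)\in\RR^m,
$$
on $[0,1]$, with Dirichlet or periodic conditions, is global in time when the noise is white in space and fractional in time with any Hurst parameter $H>1/2$. The result holds in every dimension for a class of Gaussian noises of parabolic regularity above $-3/2$, and covers the vector-valued generalised parabolic Anderson model in dimension two. The coefficients may be unbounded. The maximum principle, which is unavailable for systems, is replaced by a non-resonance property of the noise. We show that without this property a system with bounded smooth coefficients can explode.
\end{abstract}

\section{Introduction}

Gubinelli, Lejay and Tindel \cite{GLT} used Young integrals to solve $\mathrm{d}Y=-AY\vd t+B(Y)\vd X$ for a H\"older path $X$ with values in a space of distributions. Their solution is global if $B$ is globally Lipschitz on the function space in use. This condition fails for a typical composition operator $B(Y)=\si(Y)$, even if $\si$ is smooth and bounded. Their theorem on the heat equation in $[0,1]$, with Dirichlet conditions and a fractional noise, therefore holds only up to an explosion time.

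To describe the later work, consider the system
\begin{equation}\label{eq}
\partial_tu=\Delta u+\sum_{i=1}^n\si_i(u)\xi_i,\qquad u(t,x)\in\RR^m,
\end{equation}
where the noise has parabolic regularity $\theta-2$, so that $u$ has regularity $\theta$. The Young regime is $\theta>1$. A cylindrical fractional Brownian motion on $[0,1]$ allows any $\theta<2H-1/2$, and the equation has to be renormalised if $H\le3/4$. (The range $H>1/2$ is announced in \cite{GLT}, but for this noise the conditions of Theorem~3 there already require $H>5/8$.) For $\theta<1$, the following is known.
\begin{itemize}
\item Local solutions are given by rough paths \cite{GT}, regularity structures \cite{Ha,HP} and paracontrolled calculus \cite{GIP}. Deya \cite{De1,De2} treats fractional sheets, with expansions up to third order, and boundary conditions are studied in \cite{GH}.
\item For \emph{scalar} equations with bounded coefficients, explosion was ruled out by Chandra, de Lima Feltes and Weber \cite{CFW} on the torus for $\theta>0.868$, and by Shen, Zhu and Zhu \cite{SZZ} on the plane for $\theta>3-\sqrt5$. Esquivel and Schwarzfischer \cite{ES} then reached every $\theta>0$ on the torus, and Sauer and Steele \cite{SS} extended their argument to the generalised KPZ equation. These proofs use the maximum principle or the comparison principle.
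\item Bringmann and Cao \cite{BC} gave a probabilistic proof of global existence for the dynamical sine-Gordon model, in a range which corresponds to $\theta>1/2$.
\end{itemize}
Apart from noises which are white in time, where It\^o calculus applies, we know of no global result for general systems with $\theta<1$ and a noise which is singular in space. This includes the case of spatial white noise in dimension two.

\vspace{0.3cm}

The purpose of this paper is to remove the explosion time for such systems. The results are the following.
\begin{enumerate}
\item Let $1/2<\theta<1$, and let the $\si_i$ and their derivatives grow at most like $|y|^\nu$, with $\nu<\theta-1/2$. Suppose that the noise is \emph{non-resonant}, that is, its H\"older bound survives multiplication by $\si_i(\fa)$ and $D\si_i(\fa)$, with a small loss, for affine functions $\fa$ of arbitrarily large slope. Then periodic solutions of \eqref{eq} are global (Theorem~\ref{thm-global}).
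\item For every $\theta\in(2/3,1)$, there is a system with $m=2$ and trigonometric coefficients which explodes (Theorem~\ref{thm-blow}). So non-resonance cannot be omitted, and the pathwise theorems of \cite{CFW,ES} are false for systems.
\item A large class of Gaussian noises is almost surely non-resonant. We obtain global solutions on $[0,1]^d$, with Dirichlet or periodic conditions (Theorem~\ref{thm-gauss}). This covers the heat equation of \cite{GLT} with a cylindrical noise, for \emph{every} $H>1/2$ and every $m$. It also covers the two-dimensional generalised parabolic Anderson model for every $m$.
\end{enumerate}

The method can be summarised as follows. If $u$ has slope $1/\ell$, then $\si(u)$ oscillates at scale $\ell$ and may resonate with the noise. This produces a force of size $\ell^{\theta-2}$, which is superlinear in the slope. We use the local theory only below the scale $\ell$. Above it, we approximate $\si(u)\xi$ by Riemann sums, in each cell of which $u$ is replaced by an affine function. For a non-resonant noise the remaining force is of order $\ell^{2\theta-2}$, which is sublinear when $\theta>1/2$.

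Several ingredients come from earlier work. The dyadic comparison of Riemann sums is the argument of \cite{GLT}, in a form close to the non-linear Young integral of Catellier and Gubinelli \cite{CG}. The invariance of local estimates under constant shifts is the starting point of \cite{ES}. Absorbing a large profile into the noise is an idea of \cite{BC}, where the profile is deterministic. Here the profile depends on the whole noise, and the point is that a bound over the finite-dimensional family of affine profiles suffices.

\vspace{0.3cm}

Section~\ref{sec-local} recalls the local theory and derives a short-time expansion. Section~\ref{sec-global} contains the two deterministic theorems, and Section~\ref{sec-gauss} deals with Gaussian noises.

\section{The local Cauchy problem}\label{sec-local}

In Sections \ref{sec-local} and \ref{sec-global}, noises and solutions are periodic in space, with a fixed period. We fix $\theta\in(1/2,1)$, with $\theta\ne2/3$ to avoid integer degrees.

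\subsection{Models and mild solutions}

For $z=(t,x)\in\RR^{1+d}$, set $|x|=\max_l|x_l|$ and $|z|=\max(|t|^{1/2},|x|)$, and let $B(z,\la)$ be the corresponding open ball. The \emph{scales} $\la,\mu,\mu',\ell$ always belong to $\{2^{-j};\,j\ge0\}$. Put
$$
\vp^\la_z(t',x')=\la^{-d-2}\vp\big((t'-t)/\la^2,(x'-x)/\la\big).
$$
We call $\vp_z^\la$ a \emph{test function of scale $\la$ at $z$} if $\vp$ is smooth, is supported in $B(0,1)$, and has $C^{d+3}$ norm at most $1$. Let $\Lambda_\mu=\mu^2\ZZ\times\mu\ZZ^d$. Fix a smooth $\chi$ supported in $B(0,1)$ whose integer translates sum to $1$. The functions $\chi_{w,\mu}=\mu^{d+2}\chi^\mu_w$, $w\in\Lambda_\mu$, form a partition of unity.

We write $\cL=\partial_t-\Delta$, $S(t)=e^{t\Delta}$, and $\si(u)\xi=\sum_i\si_i(u)\xi_i$. On a bounded time interval, the heat kernel acts on periodic distributions supported in $\{t\ge0\}$ as $K+K_*$, where
$$
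K=\sum_\mu K_\mu,\qquad K_\mu=\mu^2\phi_0^\mu .
$$
Here $\phi$ and $K_*$ are smooth, compactly supported, and vanish for $t\le0$. The function $\phi$ is fixed, supported in $B(0,1)$, even in each space coordinate, and annihilates polynomials of degree at most $3$ \cite[Lemmas 5.5 and 7.7]{Ha}.

We use the regularity structure of \eqref{eq}, see \cite{Ha,HP}. A solution is expanded on those of the symbols
$$
\one,\quad \cI\Xi_j,\quad \mathsf X_l,\quad \cI\Xi_j\,\cI\Xi_k,\quad \cI(\Xi_j\cI\Xi_k),
$$
of degrees $0,\theta,1,2\theta,2\theta$, whose degree is less than $2-\theta$. For each such $\tau$, the \emph{noise symbol} $\Xi_i\tau$ has degree $|\tau|+\theta-2<0$. Fix $\gamma>2-\theta$ so close to $2-\theta$ that no other symbol enters the expansion to order $\gamma$. A \emph{model} means a periodic model $(\Pi,\Gamma)$, admissible for $K$, with $\Pi_z\Xi_i=\xi_i$ and $\Pi_z(\Xi_i\mathsf X_l)=(\cdot-x)_l\,\xi_i$. In particular, on bounded time intervals,
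\begin{equation}\label{holder}
|\langle\xi_i,\psi\rangle|\lesssim\la^{\theta-2}\quad\text{for every test function $\psi$ of scale $\la$.}
\end{equation}

On a strip $(s,s+\delta]\times\RR^d$, let $\mathcal D$ be the space $\mathcal D^{\gamma,0}$ of $\RR^m$-valued modelled distributions. Denote by $u$ the $\one$-component of $U$, and by $|\cdot|_\beta$ the size of the component of degree $\beta$. Set $\varrho_z=(t-s)^{1/2}$ and $\varrho_{zz'}=\varrho_z\wedge\varrho_{z'}$. The norm of $\mathcal D$ is $\|U\|=\sup|u|+[U]$, where
$$
[U]=\sup_{z,\ \beta>0}\varrho_z^\beta|U(z)|_\beta
+\sup_{0<|z-z'|\le\varrho_{zz'},\ \beta<\gamma}
\varrho_{zz'}^\gamma\frac{|U(z)-\Gamma_{zz'}U(z')|_\beta}{|z-z'|^{\gamma-\beta}} .
$$
We need three known facts. For a given model, their constants are uniform in $\delta\le1$ and in $s$ in a bounded set.

\medskip\noindent
(L1) \emph{Integration} \cite[Theorem 7.1, Lemma 7.3]{Ha}. Let $\cJ_iW$ be the abstract heat convolution of $1_{t>s}W\Xi_i$. Then $\|\cJ_iW\|\le C\delta^{\theta/2}\|W\|$. Inside the strip, $\cL$ maps the $\one$-component of $\cJ_iW$ to the reconstruction $\cR(W\Xi_i)$. If $W$ is the Taylor lift of a smooth function $f$, then $\cR(W\Xi_i)=f\xi_i$.

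\medskip\noindent
(L2) \emph{Composition} \cite[Propositions 6.12 and 6.13]{Ha}. Suppose that $[U],[U']\le M$, and that $\si_i$ and its derivatives up to a certain fixed order are bounded by $A$ on a ball containing the values of $u$ and $u'$. Then
$$
\|\si_i(U)\|\le C_MA,\qquad \|\si_i(U)-\si_i(U')\|\le C_MA\|U-U'\|.
$$
It is important that $C_M$ does not depend on $\sup|u|$. Indeed, the first bound is proved by Taylor's formula for one pair $z,z'$ at a time, with $|z-z'|\le\varrho_{zz'}$. For such a pair $|u(z)-u(z')|\lesssim M$, and one may replace $U$ by $U-u(z)\one$ and $\si_i$ by $\si_i(u(z)+\cdot)$. The second bound follows from the first one applied to $D\si_i$, and from the product estimate.

\medskip\noindent
(L3) \emph{Local solutions} (\cite[Theorem 7.8, Proposition 7.11, Corollary 7.12]{Ha}; see \cite[Section 3]{HP} for continuous data). Let the $\si_i$ be smooth, let $u(s)$ be continuous, and let $\hat h$ be the Taylor lift of $h(t)=S(t-s)u(s)$. The equation
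$$
U=\hat h+\sum_i\cJ_i\si_i(U)
$$
has a unique maximal solution. Its $\one$-component $u$ is called the solution of \eqref{eq}. It is continuous on $[s,T^*)\times\RR^d$ and locally $\theta$-H\"older for $t>s$, and it is unbounded if $T^*<\infty$. Restarting at a time before $T^*$ gives the same $u$ and the same $T^*$. If $T<T^*$, then $u\in C([s,T]\times\RR^d)$ is defined for all nearby initial data and models, and depends continuously on them.

\medskip
The next lemma identifies the solution when the model consists of functions. Here and below, $Z_j=K*\xi_j$ and $\delta Z_j=Z_j-Z_j(z)$.

\begin{lemma}\label{lem-class}
Let $\xi_i$ and $c_{ij}$ be locally bounded periodic functions. There is a model such that
\begin{equation}\label{model}
\begin{split}
\Pi_z(\Xi_i\cI\Xi_j)&=\xi_i\,\delta Z_j-c_{ij},\\
\Pi_z(\Xi_i\cI\Xi_j\cI\Xi_k)&=\xi_i\,\delta Z_j\delta Z_k-c_{ij}\,\delta Z_k-c_{ik}\,\delta Z_j,\\
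\Pi_z(\Xi_i\cI(\Xi_j\cI\Xi_k))&=\xi_i\,\Pi_z\cI(\Xi_j\cI\Xi_k)-c_{ij}\,\delta Z_k,
\end{split}
\end{equation}
the last two lines being omitted if $\theta>2/3$. If a model has this form on $\{t<T\}$, then for $t<T\wedge T^*$ the solution of \eqref{eq} is the mild solution of
\begin{equation}\label{ren}
\cL u=\sum_i\si_i(u)\xi_i-\sum_{i,j}c_{ij}\,D\si_i(u)\si_j(u).
\end{equation}
\end{lemma}

\begin{proof}
Let $\partial_j$ be the derivation on symbols which kills polynomials and maps $\cI(\Xi_k\tau)$ to $1_{j=k}\,\tau$. Then \eqref{model} reads $\Pi_z(\Xi_i\tau)=\xi_i\Pi_z\tau-\sum_jc_{ij}\Pi_z\partial_j\tau$. The algebraic conditions hold because $\partial_j$ commutes with $\Gamma_{zz'}$. The bounds on the noise symbols hold because their degrees are negative, and the other bounds follow from admissibility.

The coefficient of $\cI\Xi_j$ in $U$ is $\si_j(u)$. Hence $\sum_i\Pi_z(\si_i(U)(z)\Xi_i)$, evaluated at $w$, differs from the right-hand side of \eqref{ren} at $w$ by $O(|w-z|^\theta)$, locally uniformly. We conclude by the uniqueness part of the reconstruction theorem \cite[Theorem 3.10]{Ha}.
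\end{proof}

\subsection{Mild solutions on a short time interval}

\begin{hypothesis}\label{hyp-growth}
The functions $\si_i:\RR^m\to\RR^m$ are smooth, and for some $\nu\in[0,\theta-1/2)$,
\begin{equation}\label{growth}
|D^k\si_i(y)|\le C_k(1+|y|)^\nu\qquad\text{for all }k\ge0,\ y\in\RR^m.
\end{equation}
\end{hypothesis}

For a function $f$ of the space variable, set $\osc_\ell f=\sup_{|x-x'|\le\ell}|f(x)-f(x')|$.

\begin{lemma}\label{lem-step}
Assume Hypothesis \ref{hyp-growth}, and fix a model and $T>0$. There exist $C$ and $\ell_0>0$ with the following property. Let $\ell\le\ell_0$ and $A=\ell^{-\nu}$. Let $u$ be a solution such that, at some time $s\in[0,T]$,
$$
\|u(s)\|_\infty\le\ell^{-1}\quad\text{and}\quad\osc_\ell u(s)\le1 .
$$
Then $T^*>s+4\ell^2$. With $h(t)=S(t-s)u(s)$, we can write $u-h=v=v_1+v_2$ on $(s,s+4\ell^2]\times\RR^d$, where
$$
|v|\le CA\ell^\theta,\qquad \cL v_1=\si(h)\xi,\qquad |v_2|\le CA^2\ell^{2\theta}.
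$$
Moreover, $v$ is $\theta$-H\"older with constant $CA$ on $[s+\ell^2,s+4\ell^2]\times\RR^d$.
\end{lemma}

\begin{proof}
We have $|u(s,x)-u(s,x')|\le1+|x-x'|/\ell$, and the space derivatives of the heat kernel have mean zero. Hence
\begin{equation}\label{dh}
|\nabla^kh(t,x)|\lesssim(t-s)^{-k/2},\qquad k\ge1,\quad 0<t-s\le4\ell^2 .
\end{equation}
In particular $[\hat h]\lesssim1$. Consider the map $\mathcal M(V)=\sum_i\cJ_i\si_i(\hat h+V)$ on the unit ball of $\mathcal D$, with $\delta=4\ell^2$. The $\one$-component of $\hat h+V$ is bounded by $\ell^{-1}+1$. By (L1), (L2) and \eqref{growth}, the size and the Lipschitz constant of $\mathcal M$ are both $O(A\ell^\theta)$, which tends to $0$ with $\ell$. So $\mathcal M$ has a fixed point $V$, and
$$
\|V\|\lesssim A\ell^\theta,\qquad\|V-\mathcal M(0)\|\lesssim A^2\ell^{2\theta}.
$$
By (L3), $\hat h+V$ represents $u$. Let $v$ and $v_1$ be the $\one$-components of $V$ and $\mathcal M(0)$. Since $\si_i(\hat h)$ is the Taylor lift of $\si_i(h)$, (L1) gives $\cL v_1=\si(h)\xi$.

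On the smaller strip $\varrho_{zz'}\ge\ell$. The definition of the norm and the bounds on $\Gamma$ then give $|v(z)-v(z')|\lesssim\|V\|(|z-z'|/\ell)^\theta$ for $|z-z'|\le\ell$. For $|z-z'|>\ell$, this follows from $|v|\le\|V\|$.
\end{proof}

\section{The global Cauchy problem}\label{sec-global}

\subsection{Non-resonant noises}

Our second assumption strengthens \eqref{holder}. It is linear in $\xi$ and does not involve the rest of the model.

\begin{hypothesis}\label{hyp-nr}
Let $\nu$ be as in Hypothesis \ref{hyp-growth}. For every $T$ there is a constant $C$ such that
$$
\big|\big\langle\xi_i,\,D^k\si_i\big(a+p(\cdot-x)\big)\,\psi\big\rangle\big|\le C(1+|a|+|p|)^\nu\la^{\theta-2}
$$
for $k=0,1$, all $i$, all $a\in\RR^m$ and $p\in\RR^{m\times d}$, and every test function $\psi$ of any scale $\la$ at a point $(t,x)$ with $0\le t\le T$.
\end{hypothesis}

\begin{theorem}\label{thm-global}
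Under Hypotheses \ref{hyp-growth} and \ref{hyp-nr}, the solution of \eqref{eq} is global for every continuous periodic initial condition $u(0)$.
\end{theorem}

\begin{proof}
Suppose that $T^*<\infty$. Since $\nu<\theta-1/2<\theta/2$, we can fix $b$ with
$$
\max(2+2\nu-2\theta,\ 1+\nu-\theta/2)<b<1 .
$$
Let $\ell=4^{-j}$ with $j$ large, and set
$$
A=\ell^{-\nu},\qquad F=\ell^{-b},\qquad L=\ell^{1/2}.
$$
Implicit constants may depend on $u$, $T^*$ and the model, but not on $\ell$. Let
$$
t_\ell=\inf\{t\ge0;\ \max(\ell\|u(t)\|_\infty,\ \osc_\ell u(t))\ge1\}.
$$
By (L3), $T^*/2<t_\ell<T^*$ for small $\ell$, and the maximum equals $1$ at time $t_\ell$. Lemma~\ref{lem-step} applies at every $s\in[0,t_\ell]$.

Take a smooth function $\kappa(t)\in[0,1]$, equal to $0$ for $t\le T^*/16$ and to $1$ for $t\ge T^*/8$. Set $\bar u=\kappa u$, extended by $0$ to negative times, and $g=\cL\bar u$. Let $\Phi(\la)$ be the supremum of $|\langle g,\psi\rangle|$ over all test functions $\psi$ of scale $\la$ supported in $\{t\le t_\ell\}$. We shall bound
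$$
N=1+\sup_\la\frac{\Phi(\la)}{A\la^{\theta-2}+F}
$$
independently of $\ell$. All test functions below are non-zero and supported in $\{t\le t_\ell\}$.

\vspace{0.3cm}\noindent
{\it Step 1: early times and small scales.}
If $f$ is $\theta$-H\"older with constant $M$ on $B(z,\la)$, then $|\langle\cL f,\psi\rangle|\lesssim M\la^{\theta-2}$ for $\psi$ of scale $\la$ at $z$. The function $\bar u$ is $\theta$-H\"older on $\{t\le T^*/2\}$. Therefore
\begin{equation}\label{early}
|\langle g,\psi\rangle|\lesssim\la^{\theta-2}\quad\text{if $\psi$ has scale $\la\le L$ at $(t,x)$, with $t\le T^*/4$.}
\end{equation}
If $t>T^*/4$ and $\la\le\ell$, we apply Lemma~\ref{lem-step} with $s=t-2\ell^2$. Then $g=\cL v$ on $B(z,\la)$, and $v$ has H\"older constant $O(A)$ there. Thus
\begin{equation}\label{small}
\Phi(\la)\lesssim A\la^{\theta-2},\qquad\la\le\ell .
\end{equation}
Only finitely many scales exceed $\ell$, so $N$ is finite.

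\vspace{0.3cm}\noindent
{\it Step 2: affine approximation.}
On $\{t\le t_\ell\}$ we have $\bar u=\sum_\mu\bar u_\mu$, where $\bar u_\mu=K_\mu*g$ for $\mu<1$ and $\bar u_1=(K_1+K_*)*g$. The kernels vanish at negative times, so on this set
$$
|\bar u_\mu|+\mu|\nabla\bar u_\mu|+\mu^2\big(|\nabla^2\bar u_\mu|+|\partial_t\bar u_\mu|\big)\lesssim\mu^2\Phi(\mu)\le N(A\mu^\theta+F\mu^2).
$$
Summing over $\mu$, with a factor $\min(1,\ell/\mu)$ for the oscillation, we get
\begin{equation}\label{final}
\ell\|u(t_\ell)\|_\infty+\osc_\ell u(t_\ell)\lesssim N(A\ell^\theta+F\ell).
\end{equation}

For $\la\ge\ell$ and $z=(t,x)$ with $t<t_\ell+\la^2$, let $\fa_{z,\la}$ be the affine function of the space variable which agrees with $\bar u(t\wedge t_\ell,\cdot)$ at the points $x,x+\la e_1,\dots,x+\la e_d$. By the definition of $t_\ell$,
\begin{equation}\label{slope}
|\fa_{z,\la}(x)|+|\nabla\fa_{z,\la}|\lesssim\ell^{-1}.
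\end{equation}
Interpolation is linear. By Taylor's formula, the error it makes on $\bar u_\mu$ in $B(z,4\la)\cap\{t\le t_\ell\}$ is $O(\mu^2\Phi(\mu)\min(1,\la^2/\mu^2))$. Summing over $\mu$ gives
\begin{equation}\label{affine}
|\bar u-\fa_{z,\la}|\lesssim N\omega(\la)\quad\text{on }B(z,4\la)\cap\{t\le t_\ell\},
\end{equation}
where $\omega(\la)=A\la^\theta+F\la^2\log(2/\la)$.

\vspace{0.3cm}\noindent
{\it Step 3: the scale $\ell$.}
Let $\psi$ have scale $\ell$ at $z=(t,x)$, with $t\ge T^*/5$, and put $\fa=\fa_{z,\ell}$. We claim that
\begin{equation}\label{base}
|\langle g-\si(\fa)\xi,\psi\rangle|\lesssim NA\ell^{\theta-2}\omega(\ell).
\end{equation}
Apply Lemma~\ref{lem-step} with $s=t-2\ell^2$. On $B(z,\ell)$ we have $g=\si(h)\xi+\cL v_2$, and
$$
|\langle\cL v_2,\psi\rangle|\lesssim A^2\ell^{2\theta-2}\le A\ell^{\theta-2}\omega(\ell).
$$
The function $h-\fa$ solves the heat equation. By \eqref{affine} and the bound on $v$, it is $O(N\omega(\ell))$ on the backward parabolic cylinder of radius $\ell$ at any point of the support of $\psi$. The interior estimates for the heat equation show that its derivatives of parabolic order $k$ are $O(\ell^{-k}N\omega(\ell))$ on this support. There, by \eqref{dh} and \eqref{slope}, $h$ and $\fa$ are $O(\ell^{-1})$, and their derivatives of parabolic order $k\ge1$ are $O(\ell^{-k})$. Hence each component of
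$$
(\si_i(h)-\si_i(\fa))\psi=\int_0^1D\si_i(\fa+r(h-\fa))(h-\fa)\,\psi\vd r
$$
is $O(NA\omega(\ell))$ times a test function of scale $\ell$. Now \eqref{holder} gives \eqref{base}.

\vspace{0.3cm}\noindent
{\it Step 4: Riemann sums.}
Let $\psi$ have scale $\la\in[\ell,L]$ at $(t,x)$, with $t>T^*/4$. For $\ell\le\mu\le\la$, set
$$
I_\mu=\sum_{w\in\Lambda_\mu}\langle\si(\fa_{w,\mu})\xi,\ \chi_{w,\mu}\psi\rangle .
$$
The sum runs over the $O((\la/\mu)^{d+2})$ points $w$ with $\chi_{w,\mu}\psi\ne0$. Each $\chi_{w,\mu}\psi$ is $O((\mu/\la)^{d+2})$ times a test function of scale $\mu$ at $w$. So \eqref{base}, and Hypothesis~\ref{hyp-nr} with $k=0$ together with \eqref{slope}, give respectively
$$
|\langle g,\psi\rangle-I_\ell|\lesssim NA\ell^{\theta-2}\omega(\ell),\qquad|I_\la|\lesssim A\la^{\theta-2}.
$$
For $\mu<\la$, write $\fa=\fa_{w,\mu}$ and $\fa'=\fa_{w',2\mu}$, with $w\in\Lambda_\mu$ and $w'\in\Lambda_{2\mu}$. Then
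$$
I_\mu-I_{2\mu}=\sum_{i,w,w'}\int_0^1\big\langle\xi_i,\ D\si_i\big(r\fa+(1-r)\fa'\big)(\fa-\fa')\chi_{w,\mu}\chi_{w',2\mu}\psi\big\rangle\vd r .
$$
In a non-zero term $|w-w'|<3\mu$, and $B(w,\mu)$ meets $\{t\le t_\ell\}$. By \eqref{affine}, the affine function $\fa-\fa'$ is $O(N\omega(\mu))$ on $B(w,\mu)$, so its slope is $O(N\omega(\mu)/\mu)$. It can therefore be absorbed into the test function at the cost of a factor $N\omega(\mu)$. The argument of $D\si_i$ is again affine, and its slope and its value at $w$ are $O(\ell^{-1})$. Hypothesis~\ref{hyp-nr} with $k=1$ yields
$$
|I_\mu-I_{2\mu}|\lesssim NA\mu^{\theta-2}\omega(\mu).
$$
Furthermore,
$$
\sum_{\ell\le\mu\le L}A\mu^{\theta-2}\omega(\mu)\lesssim A^2\ell^{2\theta-2}+AFL^\theta\log(1/\ell)=\ep_\ell F,
$$
where $\ep_\ell=\ell^{b+2\theta-2-2\nu}+\ell^{\theta/2-\nu}\log(1/\ell)$ tends to $0$ with $\ell$. Together with \eqref{early} and \eqref{small}, this proves
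\begin{equation}\label{mid}
\Phi(\la)\lesssim A\la^{\theta-2}+\ep_\ell NF,\qquad\la\le L .
\end{equation}

\vspace{0.3cm}\noindent
{\it Step 5: conclusion.}
For $\la>L$, the partition of unity at scale $L$ gives $\Phi(\la)\lesssim\Phi(L)$. Since $AL^{\theta-2}\le F$, we obtain $\Phi(\la)\lesssim F+\ep_\ell NF$. With \eqref{mid}, this shows that $N\lesssim1+\ep_\ell N$. As $N$ is finite, $N\lesssim1$ for small $\ell$. The right-hand side of \eqref{final} is then $O(\ell^{\theta-\nu}+\ell^{1-b})$, which tends to $0$. The left-hand side is at least $1$, a contradiction.
\end{proof}

\subsection{An exploding solution}

We now tune the noise to the oscillations of $\si(u)$. Drivers adapted to a prescribed trajectory were used by Davie \cite{Da} for rough differential equations with unbounded vector fields. In our example the coefficients are bounded, and the growth comes from the space variable.

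\begin{theorem}\label{thm-blow}
Let $d=1$, $m=2$ and $n=8$, and let the period be $2\pi$. There are smooth functions $\si_i$, bounded together with all their derivatives, such that for every $\theta\in(2/3,1)$ there is a model for which the solution of \eqref{eq} with $u(0,x)=(\cos x,\sin x)$ has $T^*=1$.
\end{theorem}

\begin{proof}
For $t<1$, set
$$
r(t)=(1-t)^{-1/(1-\theta)},\qquad u(t,x)=r(t)(\cos x,\sin x).
$$
Then $\cL u=(g_1,g_2)=(r'+r)(\cos x,\sin x)$, with $r'=r^{2-\theta}/(1-\theta)$. Take smooth periodic $\chi_1,\chi_2$ with sum $1$, supported in $\{|\sin x|\ge1/2\}$ and $\{|\cos x|\ge1/2\}$ respectively. For $i=(j,k,f)\in\{1,2\}^2\times\{\cos,\sin\}$, define
$$
\si_i(y)=f(y_j)e_k,\qquad\xi_i=\chi_j\,g_k\,f(u_j)\ \text{ for }t<1,\qquad\xi_i=0\ \text{ for }t\ge1 .
$$
For $t<1$ we have $\sum_i\si_i(y)\xi_i=\sum_j\chi_j\cos(y_j-u_j)\,\cL u$. Consequently,
\begin{equation}\label{tuned}
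\sum_i\si_i(u)\xi_i=\cL u,\qquad\sum_iD\si_i(u)\xi_i=0 .
\end{equation}
It remains to build a model over $\xi$. All the bounds below are uniform for times bounded from below.

\vspace{0.3cm}\noindent
{\it Step 1: the noise.}
On the support of $\chi_j$ we have $|\partial_xu_j|\ge r/2$. Integrating by parts $N$ times gives, for smooth compactly supported $\psi$ and $t<1$,
\begin{equation}\label{phase}
\Big|\int\xi_i(t,x)\psi(x)\vd x\Big|\le C_N\,r(t)^{2-\theta-N}\sum_{k\le N}\|\psi^{(k)}\|_{L^1}.
\end{equation}
We regard $\xi_i$ as a distribution by integrating first in $x$ and then in $t$. Since $r^{2-\theta}\min(1,(r\la)^{-2})\le\la^{\theta-2}$, it satisfies \eqref{holder}. In particular $Z_i=K*\xi_i$ is $\theta$-H\"older.

\vspace{0.3cm}\noindent
{\it Step 2: splitting $Z_i$.}
The form of $K$ gives $\|\partial_x^kK(h,\cdot)\|_{L^1}\lesssim h^{-k/2}$ for $0<h\le1$. For $t<1$, write $Z_i=Z_i^\sharp+Z_i^\flat$, where
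$$
Z_i^\sharp(t)=\int_{2t-1}^tK(t-s,\cdot)*\xi_i(s,\cdot)\vd s .
$$
In this integral $r(s)$ is comparable to $r=r(t)$. By \eqref{phase} with $N=0$ and $N=4$,
$$
|Z_i^\sharp(t)|\lesssim\int_0^\infty r^{2-\theta}\min(1,(r^2h)^{-2})\vd h\lesssim r^{-\theta}.
$$
For $s\le2t-1$ we have $t-s\ge(1-s)/2=r(s)^{\theta-1}/2$. By \eqref{phase} with $N=2$, the $C^2$ norm of $K(t-s,\cdot)*\xi_i(s,\cdot)$ is then $O(r(s)^{2-3\theta})$, which is bounded. So $Z_i^\flat(t)$ is bounded in $C^2$.

\vspace{0.3cm}\noindent
{\it Step 3: the model.}
Since $\theta>2/3$, it suffices to define, for any two noise indices $i,i'$,
$$
\Pi_z(\Xi_i\cI\Xi_{i'})=\xi_i\,\big(Z^\flat_{i'}-Z_{i'}(z)\big).
$$
Again we integrate first in $x$, and then over $t<1$. This transforms correctly under a change of base point. At a point of $B(z,\la)$ with time $t<1$, the second factor is $O(\la^\theta+r(t)^{-\theta})$, and its first two space derivatives are bounded. The required bound of order $\la^{2\theta-2}$ follows from \eqref{phase} and from
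$$
(\la^\theta+r^{-\theta})\,r^{2-\theta}\min(1,(r\la)^{-2})\le2\la^{2\theta-2}.
$$
On $\{t<1\}$ this model has the form \eqref{model}, with $c_{ii'}=\xi_iZ^\sharp_{i'}$. By \eqref{tuned}, $u$ solves \eqref{ren}. Lemma~\ref{lem-class} and uniqueness for \eqref{ren} show that $u$ is the solution of \eqref{eq}, and it explodes at time $1$.
\end{proof}

\section{The stochastic heat equation}\label{sec-gauss}

In this section we work on $O=(0,1)^d$, with either Dirichlet or periodic boundary conditions.

\subsection{Fractional and other Gaussian noises}

\begin{hypothesis}\label{hyp-gauss}
The noise $\zeta=(\zeta_1,\dots,\zeta_n)$ is a centred stationary Gaussian distribution on $\RR^{1+d}$, which is $1$-periodic in space in the periodic case. Its covariances $E[\zeta_i(w)\zeta_j(v)]=R_{ij}(w-v)$ are locally finite signed measures, and for some $\al\in(1/2,1)$,
$$
|R_{ij}|(B(0,\la))\le C\la^{d+2\al-2},\qquad\la\le1 .
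$$
\end{hypothesis}

The time derivative of a cylindrical fractional Brownian motion with $H\in(1/2,1]$ has covariance $H(2H-1)|t|^{2H-2}\vd t\otimes\delta_0(\mathrm{d}x)$, periodised if necessary. This gives mass $2H\la^{4H-2}$ to $B(0,\la)$. So Hypothesis~\ref{hyp-gauss} holds for every $\al\in(1/2,1)$ such that
\begin{equation}\label{hurst}
\al\le2H-d/2 .
\end{equation}
The value $H=1$ corresponds to spatial white noise, constant in time.

Let $\rho$ be a smooth probability density supported in $B(0,1)$. For $\ep\in(0,1]$, let $\zeta^\ep=\rho_0^\ep*\zeta$, denote its covariance by $R^\ep$, and set $C^\ep_{ij}=\int KR_{ij}^\ep$. Given a continuous $y_0:\bar O\to\RR^m$ satisfying the boundary conditions, we consider the mild solution of
\begin{equation}\label{approx}
\cL Y^\ep=\sum_i\si_i(Y^\ep)\zeta_i^\ep-\sum_{i,j}C_{ij}^\ep\,D\si_i(Y^\ep)\si_j(Y^\ep),\qquad Y^\ep(0)=y_0 .
\end{equation}
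It is global under \eqref{growth} with $\nu\le1/2$, since the right-hand side then grows at most linearly.

We first put \eqref{approx} in the form \eqref{ren}, with $c=\sum_\mu c^\mu$. In the periodic case, take $\xi^\ep=\zeta^\ep$ and $c^\mu_{ij}=\int K_\mu R^\ep_{ij}$. In the Dirichlet case we use reflections. Let $\mathfrak f:\RR^d\to\bar O$ be even and $2$-periodic in each coordinate, and equal to the identity on $\bar O$. For $e\in\{\pm1\}^d$, let $s_e$ be the product of its entries, and let $O_e=\mathrm{diag}(e)O+2\ZZ^d$. Define
\begin{gather*}
\xi^\ep_{(i,e)}(t,x)=1_{O_e}(x)\,\zeta_i^\ep(t,\mathfrak f(x)),\qquad\si_{(i,e)}(y)=s_e\si_i(s_ey),\\
c^\mu_{(i,e),(j,e')}(t,x)=1_{e=e'}\,1_{O_e}(x)\int K_\mu R_{ij}^\ep .
\end{gather*}
The odd $2$-periodic extension of $Y^\ep$ is the mild solution of \eqref{ren} for these data. From now on, the letters $i,j,k$ denote the enlarged indices.

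Let $Q_{ij}(w,v)=E[\xi_i^\ep(w)\xi_j^\ep(v)]$. Uniformly in $\ep$ and $w$,
\begin{equation}\label{cov}
\int_{B(w,\la)}|Q_{ij}(w,v)|\vd v\lesssim\la^{d+2\al-2}.
\end{equation}
For $R^\ep$ this follows from Hypothesis~\ref{hyp-gauss} if $\la\ge\ep$, and from the bound $|R^\ep|\lesssim\ep^{2\al-4}$ on $B(0,\ep)$ if $\la<\ep$. It passes to $Q$ because $\mathfrak f$ is $1$-Lipschitz and is an isometry on each unit cell. Here and below, multiplying the radius of a ball by a fixed number only changes the constants.

Write $\|\cdot\|_2$ for the norm of $L^2(\Omega)$ and $\diamond$ for the Wick product. On a finite sum of Wiener chaoses all the $L^r$ norms, $r<\infty$, are equivalent. If a random field $f$ is supported in a ball of radius $\la$ and takes values in the chaoses of order at most $2$, then
\begin{equation}\label{wick}
\Big\|\int f(w)\diamond\xi_i^\ep(w)\vd w\Big\|_2\lesssim\la^{d+\al}\sup_w\|f(w)\|_2 .
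\end{equation}
Indeed, symmetrisation decreases the norm of a kernel. So for $f$ in the chaos of order $k$, the square of the left-hand side is at most $(k+1)\iint E[f(w)f(v)]Q_{ii}(w,v)\vd w\vd v$, and \eqref{cov} applies.

Finally, for deterministic $f$ supported in a fixed compact set, Young's convolution inequality gives $\|\langle\zeta_i,f\rangle\|_2\lesssim\|f\|_{L^2}$. Hence $\langle\xi^\ep_i,f\rangle$ converges in $L^2(\Omega)$ for every such $f\in L^2$, with the same bound. By dominated convergence over Fourier modes, $\xi^\ep$ converges in every $L^r(\Omega)$ to a Gaussian limit $\xi$, in a local Sobolev space of sufficiently negative order. This limit does not depend on $\rho$, and it satisfies \eqref{wick} for deterministic $f$.

\begin{lemma}\label{lem-nr}
Assume Hypothesis \ref{hyp-gauss} and \eqref{growth}. Let $\theta<\al$ and $\nu'>\nu$. Then, almost surely, $\xi$ satisfies the bound of Hypothesis~\ref{hyp-nr} with $\nu'$ in place of $\nu$.
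\end{lemma}

\begin{proof}
Fix a smooth $\chi_0$, supported in $B(0,3)$ and equal to $1$ on $B(0,2)$. For $q\in\ZZ^{1+d}$, set $\Theta_q(z)=\chi_0(z)\exp(\mathrm{i}\pi q\cdot z/10)$. For $w=(t,x)\in\Lambda_\la$ in a fixed compact set, consider
$$
J(a,p)=\big\langle\xi_i,\ D^k\si_i(a+p(\cdot-x))\,(\Theta_q)^\la_w\big\rangle .
$$
This is a smooth Gaussian field in $(a,p)$. By \eqref{wick}, the $L^r(\Omega)$ norms of $J$ and of its first derivatives are $O((1+|a|+|p|)^\nu\la^{\al-2})$, uniformly in $q$. Apply the Sobolev embedding $W^{1,r}\subset L^\infty$ on each unit cube of the parameter space, and sum over the cubes. For large $r$ this gives
$$
E\sup_{a,p}\big|(1+|a|+|p|)^{-\nu'}J(a,p)\big|^r\lesssim\la^{r(\al-2)}.
$$
Multiply by $\la^{r(2-\theta)}(1+|q|)^{-r}$, and sum over $q$, over the $O(\la^{-d-2})$ points $w$, and over $\la$. The sum is finite when $r(\al-\theta)>d+2$. Thus, almost surely, with a single random constant $C$,
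$$
|J(a,p)|\le C(1+|q|)(1+|a|+|p|)^{\nu'}\la^{\theta-2}.
$$

Any test function of scale $\la$ can be written $\tilde\vp^\la_w$, with $w\in\Lambda_\la$ and $\tilde\vp$ supported in $B(0,2)$. Moving the centre to $w$ changes $a$ by $O(|p|)$. Fourier expansion gives $\tilde\vp=\sum_q\tilde\vp_q\Theta_q$ with $|\tilde\vp_q|\lesssim(1+|q|)^{-d-3}$. Summing over $q$ proves the bound on compact sets, and periodicity extends it to all $x$.
\end{proof}

\subsection{The renormalised model}

For fractional sheets on the line, models of this order are constructed in \cite{De1,De2}. We give a direct proof which covers our covariances and the reflected noise.

\begin{proposition}\label{prop-model}
Assume Hypothesis \ref{hyp-gauss}, and let $\theta\in(1/2,\al)$, $\theta\ne2/3$. The models \eqref{model} built from $\xi^\ep$ and $c=\sum_\mu c^\mu$ converge in probability as $\ep\to0$. The limit is a model over $\xi$ which does not depend on $\rho$.
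\end{proposition}

\begin{proof}
We drop the index $\ep$; all bounds are uniform in it. Fix a compactly supported $\vp$ with sufficiently many derivatives, and let $\psi=\vp_z^\la$. We first show that, for every noise symbol $\tau$,
\begin{equation}\label{moment}
\|\langle\Pi_z\tau,\psi\rangle\|_2\lesssim\la^{|\tau|+\al-\theta}.
\end{equation}
For $\Xi_i$ and $\Xi_i\mathsf X_l$, this is \eqref{wick}. For the other symbols, set
$$
[\mu:\la]=\min(\mu/\la,\la/\mu)^\eta,\qquad\eta=\min(1-\al,2\al-1)>0,
$$
so that $\sum_\mu[\mu:\la]\lesssim1$. Let $Z_j^\mu=K_\mu*\xi_j$ and $\delta Z_j^\mu=Z_j^\mu-Z_j^\mu(z)$. For $|w-z|\lesssim\la$, \eqref{wick} bounds $\|\delta Z^\mu_j(w)\|_2$ by a multiple of $\mu^\al\min(1,\la/\mu)$. Hence
\begin{equation}\label{dz}
\|\delta Z_j^\mu(w)\|_2\lesssim\la^\al[\mu:\la].
\end{equation}

\vspace{0.3cm}\noindent
{\it Step 1: the counterterms.}
Define
$$
q^\mu_{ij}(w)=\int K_\mu(w-v)Q_{ij}(w,v)\vd v,\qquad\tilde q^\mu_{ij}(v)=\int K_\mu(w-v)Q_{ij}(w,v)\vd w .
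$$
By \eqref{cov}, the functions $q^\mu$, $\tilde q^\mu$ and $c^\mu$ are $O(\mu^{2\al-2})$. Since $\zeta$ is stationary and $K_\mu$ is even in each space coordinate, they coincide outside the $\mu$-neighbourhood of the hyperplanes $\{x_l\in\ZZ\}$. So, for $\mu\le\la$,
\begin{equation}\label{wall}
\la^{-d-2}\int_{B(z,\la)}\big(|q^\mu-c^\mu|+|\tilde q^\mu-c^\mu|\big)\lesssim\mu^{2\al-1}/\la .
\end{equation}
Let $M_{ij}^\mu(w)=E[\xi_i(w)\delta Z_j^\mu(w)]-c_{ij}^\mu(w)$. For all $\mu$ we have
\begin{equation}\label{mean}
\la^{-d-2}\int_{B(z,\la)}|M^\mu_{ij}|\lesssim\la^{2\al-2}[\mu:\la].
\end{equation}
Indeed, if $\mu>\la$, then \eqref{cov} gives $|M^\mu_{ij}|\lesssim\mu^{2\al-2}$ on the ball. If $\mu\le\la$, we use \eqref{wall}. The remaining term $E[\xi_i(w)Z^\mu_j(z)]$ contributes $O(\mu^2\la^{2\al-4})$, by \eqref{cov} and $\|K_\mu\|_{L^1}\lesssim\mu^2$.

\vspace{0.3cm}\noindent
{\it Step 2: the first two lines of \eqref{model}.}
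The first line is the sum over $\mu$ of
$$
\pi^\mu_{z,ij}=\xi_i\,\delta Z_j^\mu-c_{ij}^\mu=\xi_i\diamond\delta Z_j^\mu+M_{ij}^\mu .
$$
By \eqref{wick}, \eqref{dz} and \eqref{mean}, for any bounded deterministic $f$ supported in $B(z,\la)$,
\begin{equation}\label{two}
\|\langle\pi^\mu_{z,ij},f\rangle\|_2\lesssim\la^{d+2\al}[\mu:\la]\,\|f\|_\infty .
\end{equation}
The second line is the sum over $\mu,\mu'$ of
$$
\xi_i\diamond(\delta Z_j^\mu\,\delta Z_k^{\mu'})+M_{ij}^\mu\,\delta Z_k^{\mu'}+M_{ik}^{\mu'}\,\delta Z_j^\mu .
$$
Tested against $\psi$, this has norm $O(\la^{3\al-2}[\mu:\la][\mu':\la])$, by the same three estimates. Summation gives \eqref{moment} in both cases.

\vspace{0.3cm}\noindent
{\it Step 3: the third line of \eqref{model}.}
This line is the sum over $\mu,\mu'$ of
$$
P^{\mu\mu'}=\xi_i\,\big(W-W(z)-\nabla W(z)\cdot(\cdot-x)\big)-c_{ij}^\mu\,\delta Z_k^{\mu'},\qquad W=K_\mu*\pi^{\mu'}_{z,jk}.
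$$
Put $\Sigma=[\mu':\mu]+[\mu':\la]$. We claim that
\begin{equation}\label{three}
\|\langle P^{\mu\mu'},\psi\rangle\|_2\lesssim\la^{3\al-2}[\mu:\la]\,\Sigma,
\end{equation}
which is summable and implies \eqref{moment}. For a deterministic kernel $\Psi$, Wick's formula writes $\iint\Psi(w,v)\xi_i(w)\pi^{\mu'}_{z,jk}(v)\vd w\vd v$ as $J_1+J_2+J_3$, with
\begin{align*}
J_1&=\int\xi_i(w)\diamond\langle\pi^{\mu'}_{z,jk},\Psi(w,\cdot)\rangle\vd w,\\
J_2&=\int\xi_j(v)\,E\big[\langle\xi_i,\Psi(\cdot,v)\rangle\,\delta Z_k^{\mu'}(v)\big]\vd v,\\
J_3&=\iint\Psi(w,v)Q_{ij}(w,v)\,\delta Z_k^{\mu'}(v)\vd w\vd v .
\end{align*}
Set also $J_4=\int\psi\,c_{ij}^\mu\,\delta Z_k^{\mu'}$.

If $\mu>\la$, we take, for $w=(t',x')$,
$$
\Psi(w,v)=\psi(w)\big(K_\mu(w-v)-K_\mu(z-v)-\nabla K_\mu(z-v)\cdot(x'-x)\big).
$$
Then $\langle P^{\mu\mu'},\psi\rangle=J_1+J_2+J_3-J_4$. The kernel $\Psi$ is $O(\la^{-d}\mu^{-d-2})$, and it is supported where $|w-z|\lesssim\la$ and $|v-z|\lesssim\mu$. We use \eqref{cov} and \eqref{wick}, together with \eqref{dz} and \eqref{two} at scale $\mu$, to get
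$$
\|J_1\|_2+\|J_2\|_2\lesssim\la^\al\mu^{2\al-2}\Sigma,\qquad\|J_3\|_2\lesssim\la^2\mu^{3\al-4}\Sigma .
$$
Moreover $\|J_4\|_2\lesssim\la^\al\mu^{2\al-2}\Sigma$ by \eqref{dz}. These bounds imply \eqref{three}.

If $\mu\le\la$, we take $\Psi(w,v)=\psi(w)K_\mu(w-v)$. Now $\langle P^{\mu\mu'},\psi\rangle$ differs from $J_1+J_2+J_3-J_4$ by the terms containing $W(z)$ and $\nabla W(z)$. By \eqref{wick}, and \eqref{two} at scale $\mu$, their norm is $O(\la^{\al-1}\mu^{2\al-1}\Sigma)$. The identity $\pi^{\mu'}_{z,jk}=\pi^{\mu'}_{w,jk}+\delta Z_k^{\mu'}(w)\,\xi_j$ gives, on the support of $\psi$,
$$
\|W(w)\|_2\lesssim\mu^{2\al}[\mu':\mu]+\mu^\al\la^\al[\mu':\la].
$$
Also $\|\langle\xi_i,\Psi(\cdot,v)\rangle\|_2\lesssim\la^{-d-2}\mu^\al$. Hence \eqref{wick} yields $\|J_1\|_2+\|J_2\|_2\lesssim\la^{2\al-2}\mu^\al\Sigma$. Finally, $J_3-J_4=\int f(v)\,\delta Z_k^{\mu'}(v)\vd v$, where
$$
f(v)=\psi(v)(\tilde q_{ij}^\mu-c_{ij}^\mu)(v)+\int(\psi(w)-\psi(v))K_\mu(w-v)Q_{ij}(w,v)\vd w .
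$$
In the last integral $|\psi(w)-\psi(v)|\lesssim\mu\la^{-d-3}$. By \eqref{cov} and \eqref{wall}, $\|f\|_{L^1}\lesssim\mu^{2\al-1}/\la$. Thus $\|J_3-J_4\|_2\lesssim\la^{\al-1}\mu^{2\al-1}\Sigma$, and \eqref{three} follows.

\vspace{0.3cm}\noindent
{\it Step 4: convergence.}
For fixed $\mu,\mu'$, each term in the above decompositions of \eqref{model} is a continuous polynomial function of $\xi^\ep$, $c^\mu$ and $c^{\mu'}$. This is because, in each product, all factors but one are smoothed by a kernel. Since $\xi^\ep$ converges and each $c^\mu$ converges uniformly, the term converges in $L^2(\Omega)$ to a limit independent of $\rho$. Our bounds are summable in $\mu,\mu'$, so each $\langle\Pi^\ep_z\tau,\vp^\la_z\rangle$ converges in every $L^r(\Omega)$.

We now use the wavelet criterion for models (\cite[Proposition 3.32 and Theorem 5.14]{Ha}, applied inductively as in the proof of \cite[Theorem 10.7]{Ha}). Let $\vp$ be a sufficiently regular compactly supported scaling function. The norm of an admissible model on a compact set is bounded by a polynomial in
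$$
\max_\tau\ \sup_\la\ \max_{z\in\Lambda_\la\cap\mathfrak K}\ \la^{-|\tau|}|\langle\Pi_z\tau,\vp_z^\la\rangle|,
$$
where $\tau$ runs over the noise symbols and $\mathfrak K$ is a larger compact set. On bounded sets of models, the distance between two models is bounded by a multiple of the same expression for their difference.

Bound the $r$-th power of this expression by the sum over $\tau,\la,z$, with $r(\al-\theta)>d+2$. By \eqref{moment} and dominated convergence, our models are bounded and Cauchy in probability.
\end{proof}

\subsection{Global solutions}

\begin{theorem}\label{thm-gauss}
Let $d,m,n\ge1$. Assume Hypothesis \ref{hyp-gauss}, and let the smooth functions $\si_i:\RR^m\to\RR^m$ satisfy \eqref{growth} with $0\le\nu<\al-1/2$. Impose Dirichlet or periodic conditions on $O$, and let $y_0$ be continuous and satisfy them. Then there is a continuous random field $Y$ on $[0,\infty)\times\bar O$, independent of $\rho$, such that for every $T>0$ the solutions of \eqref{approx} satisfy
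$$
\sup_{[0,T]\times\bar O}|Y^\ep-Y|\longrightarrow0\quad\text{in probability as }\ep\to0 .
$$
On a single event of probability one, $Y$ is defined for all times and all $y_0$, and the map $y_0\mapsto Y$ is continuous into $C([0,T]\times\bar O)$ for every $T$.
\end{theorem}

\begin{proof}
Choose $\theta<\al$, $\theta\neq2/3$, and $\nu'$ such that $\nu<\nu'<\theta-1/2$. Proposition~\ref{prop-model} gives a limit model over $\xi$. By Lemma~\ref{lem-nr}, Hypotheses \ref{hyp-growth} and \ref{hyp-nr} hold almost surely with exponent $\nu'$. On this event, Theorem~\ref{thm-global} shows that all solutions of \eqref{eq} for the limit model are global. Let $Y$ be the restriction to $\bar O$ of the solution started from the odd or periodic extension of $y_0$. By Lemma~\ref{lem-class}, $Y^\ep$ is obtained in the same way from the model at level $\ep$. Both assertions now follow from the continuity in (L3).
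\end{proof}

By \eqref{hurst}, we obtain the following special cases.

\begin{corollary}
Let the $\zeta_i$ be time derivatives of independent cylindrical fractional Brownian motions. The conclusion of Theorem~\ref{thm-gauss} holds for every $m$ in each of these cases:
\begin{enumerate}
\item $d=1$, $1/2<H\le1$ and $\nu<\min(2H-1,1/2)$;
\item $d=2$, $3/4<H\le1$ and $\nu<2H-3/2$.
\end{enumerate}
In particular, the $\RR^m$-valued generalised parabolic Anderson model, driven by spatial white noise on the two-dimensional torus or on the square, does not explode if $\nu<1/2$.
\end{corollary}

\begin{remark}
One may add any convergent family of constants to $C^\ep$. It is absorbed into $c^1$, and no estimate changes. For the cylindrical noise with $d=1$ and $H>3/4$ we have $|c^\mu|\lesssim\mu^{4H-3}$, so $C^\ep$ itself converges. In this Young regime, the conclusion therefore holds with no counterterm.
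\end{remark}

\begin{remark}
We ask for more smoothness of $\si$ than the $C_b^2$ assumption of \cite{GLT}, although only finitely many derivatives are used. For scalar periodic equations with bounded coefficients, \cite{ES} also covers $\theta\le1/2$. We do not treat systems in that range. The error $\ell^{2\theta-2}$ in the proof of Theorem~\ref{thm-global} is then no longer small compared with the slope $\ell^{-1}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BC} B. Bringmann and S. Cao. Global well-posedness of the dynamical sine-Gordon model up to $6\pi$. \emph{Ann. Probab.} 54 (2026), 1564--1607.

\bibitem{CG} R. Catellier and M. Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.} 126 (2016).

\bibitem{CFW} A. Chandra, G. de Lima Feltes and H. Weber. A priori bounds for the generalised parabolic Anderson model. \emph{Comm. Pure Appl. Math.} 79 (2026), 1315--1394.

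\bibitem{Da} A. M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express} (2008).

\bibitem{De1} A. Deya. On a modelled rough heat equation. \emph{Probab. Theory Related Fields} 166 (2016).

\bibitem{De2} A. Deya. Construction and Skorohod representation of a fractional $K$-rough path. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{ES} S. Esquivel and F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911 (2026).

\bibitem{GH} M. Gerencs\'er and M. Hairer. Singular SPDEs in domains with boundaries. \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{GIP} M. Gubinelli, P. Imkeller and N. Perkowski. Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3 (2015).

\bibitem{GLT} M. Gubinelli, A. Lejay and S. Tindel. Young integrals and SPDEs. \emph{Potential Anal.} 25 (2006); arXiv:math/0407294.

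\bibitem{GT} M. Gubinelli and S. Tindel. Rough evolution equations. \emph{Ann. Probab.} 38 (2010).

\bibitem{Ha} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014), 269--504.

\bibitem{HP} M. Hairer and \'E. Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67 (2015).

\bibitem{SS} J. Sauer and R. Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096 (2026).

\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu. Global well-posedness for generalized parabolic Anderson model on the whole plane. arXiv:2606.26681 (2026).

\end{thebibliography}

\end{document}
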